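\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\SDA}{SDA}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ez}{\mathbb{E}_0}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ol}{\overline}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Statistical Query Lower Bounds Imply Memory Lower Bounds\\ for Any Number of Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

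\begin{document}
\maketitle

\begin{abstract}
Brennan, Bresler, Hopkins, Li and Schramm showed that statistical dimension and low-degree polynomials give almost the same lower bounds, and asked which other models of computation obey them. We show that they bind algorithms that have limited memory and may reread their data. Suppose a problem has bounded likelihood ratios and statistical dimension $2^\ell$ at $m_0$ samples. Under mild conditions, an estimator that makes $q$ passes over $m$ samples with $s$ bits of memory needs $qs=\Omega(\ell\log(m_0/m))$.

For learning an $n$-bit parity this gives $s=\Omega(n^2/q)$ unless $m$ is exponential in $n$, which is tight for every $q\le n$. The previous bound decayed doubly exponentially in $q$.

For noisy problems we also rule out tests with constant error. In particular, detecting a noisy parity of bias $\beta$ in one pass over $m\le 2^{c\sqrt n}$ samples needs $\Omega(n^2/(\beta^2\log m))$ bits, which is optimal up to the factor $\log m$. With quantum memory it needs $\Omega(n^2/(\beta\log m))$ qubits.
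\end{abstract}

\section{Introduction}

A lower bound against one restricted class of algorithms is modest evidence that a statistical problem is hard. The evidence improves when many classes fail together, and improves again when a theorem explains why. Brennan, Bresler, Hopkins, Li and Schramm \cite{BBHLS21} proved such a theorem for statistical query (SQ) algorithms and low-degree tests. They asked how far lower bounds transfer among the other models in common use. The question has since become more pressing, because low-degree bounds are now known not to imply hardness for all polynomial-time algorithms \cite{Mao26}.

This paper is about memory. A memory-bounded algorithm reads samples one at a time and may do any computation on its state and the current sample. Unlike an SQ algorithm, it sees individual samples exactly, and it can store some of them and combine them later.

For one pass over the data there is a satisfying theory. Raz \cite{Raz16} proved that learning a parity on $n$ bits needs $\Omega(n^2)$ memory or exponentially many samples. Garg, Raz and Tal \cite{GRT18} extended this to every concept class with large SQ dimension. But algorithms usually reread their data, as stochastic gradient descent does when it runs for many epochs, and much less is known about that. The best general bound for $q$ passes \cite{LTWY23} loses a factor doubly exponential in $q$, so it says nothing beyond $O(\log\log n)$ passes. We ask:
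\begin{quote}
\emph{Do SQ and low-degree lower bounds constrain algorithms that can reread their data? How much memory is each additional pass worth?}
\end{quote}
We show that they do. Allowing $q$ passes divides the memory lower bound by only $q$, and for parity this is the truth.

\subsection{Hypothesis Testing and Models of Computation}

\paragraph{Testing and Estimation.}
A problem consists of a null distribution $D_\emptyset$, a family of alternatives $\{D_u\}$, and a prior $\mu$ on $u$. Write $\ol D_u=dD_u/dD_\emptyset$ and $\phi_u=\ol D_u-1$. Inner products are taken in $L^2(D_\emptyset)$. We compare two experiments, and draw $u\sim\mu$ in both. Under $\Pp_1$ the samples $x_1,\dots,x_m$ are i.i.d.\ from $D_u$. Under $\Pp_0$ they are i.i.d.\ from $D_\emptyset$, independently of $u$.

The \emph{advantage} of a test is the absolute difference of its acceptance probabilities under $\Pp_1$ and $\Pp_0$. For an estimator, the probability of success under $\Pp_0$ is at most that of the best blind guess.

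\paragraph{Statistical Dimension and Low-Degree Polynomials.}
A distribution $\nu$ is \emph{$Q$-dense} if $\nu\le Q\mu$ as measures.

\begin{definition}[Statistical dimension]
We write $\SDA(m_0)\ge Q$ if $\E_{u,v\sim\nu}|\ip{\phi_u,\phi_v}|\le 1/m_0$ for every $Q$-dense $\nu$.\footnote{The $Q$-dense distributions are the conditionings of $\mu$ on events of probability at least $1/Q$, where events may use auxiliary randomness. With that convention this is the notion of \cite{FGRVX17}. The version in \cite{BBHLS21} allows joint events in $(u,v)$ and is a stronger hypothesis.}
\end{definition}

This is the standard certificate that SQ algorithms with the accuracy of $\Theta(m_0)$ samples need $\Omega(Q)$ queries \cite{FGRVX17}. The \emph{low-degree likelihood ratio} of samplewise degree $d$ is
\[
L_m^{\le d}(x)=\E_{u\sim\mu}\sum_{T\subseteq[m],\,|T|\le d}\phi_u(x_T),
\qquad\text{where}\quad \phi_u(x_T)=\prod_{i\in T}\phi_u(x_i).
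\]
A bound on $\|L_m^{\le d}-1\|$ rules out distinguishers that are sums of functions of $d$ samples each.

\paragraph{Multi-Pass Algorithms.}
\begin{definition}
A \emph{$q$-pass algorithm with memory $s$} has a set $\Sigma$ of $2^s$ states and reads $x_1,\dots,x_m$ in this order $q$ times. Its state after sample $j$ of pass $t$ is $\sigma_{t,j}=\tau_{t,j}(\sigma_{t,j-1},x_j)$, where the maps $\tau_{t,j}$ are arbitrary. The state $\sigma_{1,0}$ is fixed, $\sigma_{t+1,0}=\sigma_{t,m}$, and the output is a function of $\sigma_{q,m}$. A randomized algorithm is a distribution over deterministic ones.
\end{definition}

Only the state carried between samples counts as memory. Computation and random bits are free.

\subsection{Our Results}

Our main theorem says that a planted signal cannot make any outcome of a small-memory algorithm much more likely than it is under the null. Logarithms are to base $2$.

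\begin{theorem}[Main Theorem, see Theorem~\ref{thm:general}]\label{thm:main}
Suppose that $\ol D_u\le 1+b$ for all $u$, and that $\SDA(m_0)\ge 2^\ell$ with $\ell\ge64$. Suppose that
\[
k:=\frac{\log\big(1+\frac{b\ell m_0}{100m}\big)}{\log(1+b)}\ \ge\ 16 .
\]
If a $q$-pass algorithm on $m$ samples has memory $s$ with $qs\le k\ell/100$, then every event $E$ determined by its output and by $u$ satisfies
\[
\Pp_1[E]\le 2^{\ell/8}\,\Pp_0[E]+5qm^3\,2^{-\ell/2}.
\]
\end{theorem}

Think of $\ell\ge C\log(qm)$ for a large constant $C$. The theorem then rules out every estimation task at which guessing succeeds with probability at most $2^{-\ell/4}$. It also rules out every test whose type I error is that small. For constant $b$ the requirement is $qs=\Omega(\ell\log(m_0/m))$. For very weak signals, with $b\ell m_0\le 100m$, it is $qsm=\Omega(\ell^2m_0)$. Theorem~\ref{thm:general} replaces the pointwise bound on $\ol D_u$ by a moment condition.

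By the equivalence of \cite{BBHLS21}, one may start from a low-degree bound instead.

\begin{corollary}\label{cor:lowdeg}
If $d\ge 64$ is even, $d\le m_1$, and $\|L_{m_1}^{\le d}-1\|\le1$, then Theorem~\ref{thm:main} applies with $\ell=d$ and $m_0=m_1/(4d)$.
\end{corollary}

To rule out tests with constant error we add noise, as \cite{BBHLS21} do. If $\ol D_u\le2$ and each sample is replaced by a null sample with probability $\delta$, the new problem has $|\phi_u|\le1-\delta$. Classification noise is an example.

\begin{theorem}[Noise-Robust Testing]\label{thm:test}
For every $\delta\in(0,1/2]$ there is $c>0$ such that the following holds. Suppose that $|\phi_u|\le b\le1-\delta$ for all $u$, and that $\E_{u,v\sim\mu}|\ip{\phi_u,\phi_v}|\le b^22^{-r}$. Let $2\le m\le 2^{\sqrt{cr}}$ and $q\le2^{r/40}$. A $q$-pass test on $m$ samples with memory $s$ has advantage at most $2^{-cr/\log m}$ if either
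\[
qs\le\frac{c\,r^2}{b\log m}\,,\qquad\text{or}\qquad q=1\ \text{ and }\ s\le\frac{c\,r^2}{b^2\log m}\,.
\]
\end{theorem}

\begin{remark}[What is not proved]
Our passes all read the data in the same order. When $m_0/m$ is only polynomial and $b$ is constant, Theorem~\ref{thm:main} exceeds $\ell$ by only a logarithmic factor, and we do not claim that it is tight in that regime. We do not obtain a quadratic multi-pass bound for constant-error \emph{testing} of noiseless parity.
\end{remark}

\subsubsection{Overview of Techniques}

\paragraph{Proof Sketch of Theorem~\ref{thm:main}.}
Fix an interval of the stream, and guess the states in which the first $t$ passes enter it. The $t$ passes can then be run side by side, as a single pass with memory $ts$. We track the likelihood ratio of $u$ given the state of this parallel run, and stop tracking $u$ once the ratio exceeds a threshold $\Lambda$. A moment argument from the one-pass theory \cite{Raz17,GRT18} shows that, for all but extremely unlikely states, the mass above the threshold is $O(m\Lambda^22^{-\ell})$.

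The difficulty is that the real entry states depend on the data, and so carry information about $u$. Our solution is to run the stopping rule for \emph{all intervals at once}, with one common threshold. Consider the first moment in the real execution at which any of these rules fires. Cutting the stream at the ends of the responsible interval splits the likelihood into three factors. The rules for the left and right pieces have not fired yet, so those two factors are at most $\Lambda$ each. The middle factor contributes only its mass above the threshold, which is small enough to absorb $\Lambda^2$. There is no induction on passes, so no parameter deteriorates from one pass to the next.

\paragraph{Noisy Problems.}
We expand the likelihood as in Forbes and Kelley \cite{FK18}. The terms of samplewise degree below $d$ form the low-degree likelihood ratio, which is small. The other terms are controlled by a level-$d$ inequality (Lemma~\ref{lem:level}). It says that $S$ bits of memory see degree-$d$ correlations about as well as $S/r$ stored samples do. Noise damps these correlations exponentially in $d$. With several passes, the algorithm could learn about $u$ late in the stream and exploit this when it rereads the beginning. The main theorem bounds that effect.

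\subsubsection{Applications}

Section~\ref{sec:examples} gives the following consequences.
\begin{itemize}
\item \textbf{Parity.} With $q\le n$ passes and $n\le m\le2^{cn}$ samples, the memory needed to learn an $n$-bit parity is $\Theta(n^2/q)$ (Theorem~\ref{thm:parity}).
\item \textbf{Noisy parity.} For bias $\beta$, one pass needs $\Omega(n^2/(\beta^2\log m))$ bits (Corollary~\ref{cor:lpn}). This is the bound conjectured in \cite{GKLR21}, up to the factor $\log m$ and for $m\le2^{c\sqrt n}$.
\item \textbf{Quantum memory.} The same problem needs $\Omega(n^2/(\beta\log m))$ qubits (Theorem~\ref{thm:quantum}).
\item \textbf{Non-Gaussian component analysis.} If the hidden component has bounded likelihood ratio and matches $p$ moments, estimation needs $qs=\Omega(np)$ or $qm\ge2^{\Omega(p)}$ (Corollary~\ref{cor:ngca}).
\end{itemize}
In addition, the general one-pass theorem of \cite{GRT18} holds for $q$ passes with the memory bound divided by $q$ (Corollary~\ref{cor:extractor}).

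\subsection{Prior Work}

Several recent papers derive rigorous consequences from low-degree bounds, for symmetric statistics and subgraph counts \cite{HKKLMT26} and for eigenvalue tests \cite{CL26}. They do not treat memory.

\paragraph{One Pass.}
Steinhardt, Valiant and Wager \cite{SVW16} related memory, communication and statistical queries, and conjectured the parity bound that Raz proved \cite{Raz16}. General theorems followed in \cite{Raz17,GRT18,BOY18}, and a connection with SQ dimension in both directions in \cite{GLM20}. Testing is treated in \cite{GKR20}, noise in \cite{GKLR21}, and hybrid classical and quantum memory in \cite{LRZ23}. Lemma~\ref{lem:mass} uses two ideas from \cite{Raz17,GRT18}: truncating large posterior values, and measuring progress by a high moment.

\paragraph{Several Passes.}
For parity, Garg, Raz and Tal \cite{GRT19} proved that two passes need $\Omega(n^{3/2})$ memory or $2^{\Omega(\sqrt n)}$ samples. Lyu, Tal, Wu and Yang \cite{LTWY23} proved the tight bound for every constant number of passes. The idea of running passes side by side from guessed states appears in both papers. The argument over all intervals in Section~\ref{sec:general} is, to our knowledge, new.

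Communication complexity gives multi-pass bounds for several statistical problems \cite{DS18,DH24}. These bound the product $qsm$, so they become trivial when samples are plentiful. Level-$d$ inequalities have been used for streaming lower bounds in other settings, for instance in \cite{KK19}, and \cite{BRW08} gives a matrix-valued inequality for quantum memory.

\paragraph{Organization.}
After the preliminaries, Section~\ref{sec:general} proves the general multi-pass theorem and Section~\ref{sec:sda} deduces Theorem~\ref{thm:main}. Section~\ref{sec:noise} proves Theorem~\ref{thm:test}, and Section~\ref{sec:examples} contains the applications. The matching algorithm for parity is in Appendix~\ref{app:upper}.

\section{Preliminaries}

We write $\Ez$ for expectation under $\Pp_0$, and $\E_u$ for expectation over $u\sim\mu$. All our bounds survive averaging over an algorithm's random bits, so in the classical lower bounds we assume that algorithms are deterministic. We ignore states of null probability zero, since they also have probability zero under every $D_u$.

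\paragraph{The Low-Degree Likelihood Ratio.}
Since each $\phi_u$ has mean zero and the samples are independent,
\begin{equation}\label{eq:ldlr}
\|L_m^{\le d}-1\|^2=\sum_{t=1}^d\binom mt\E_{u,v\sim\mu}\ip{\phi_u,\phi_v}^t ,
\end{equation}
and each term is a squared norm. The next fact is from \cite[Section 3]{BBHLS21}. It gives Corollary~\ref{cor:lowdeg}.

\begin{fact}
If $d\le m_1$ is even and $\|L_{m_1}^{\le d}-1\|\le1$, then $\SDA(m_1/(4d))\ge2^d$.
\end{fact}
\begin{proof}
By \eqref{eq:ldlr}, $\E_{u,v\sim\mu}\ip{\phi_u,\phi_v}^d\le(d/m_1)^d$. If $\nu$ is $2^d$-dense, the same moment under $\nu\otimes\nu$ is at most $4^d(d/m_1)^d$. Take $d$-th roots.
\end{proof}

\paragraph{Moments of Dense Mixtures.}
For a distribution $\nu$ let $\ol D_\nu=\E_{u\sim\nu}\ol D_u$. For real $k\ge1$ define
\[
R(k,\ell)=\sup\Big\{\E_{x\sim D_\emptyset}\ol D_\nu(x)^k\ :\ \nu\text{ is $2^\ell$-dense}\Big\}\ \ge\ 1 .
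\]
This is the only property of the problem that the next section uses.

\section{Bounds on Moments Imply Bounds on Memory}\label{sec:general}

\begin{theorem}\label{thm:general}
Let $k\ge12$, $L\ge8$ and $\ell\ge1$, and suppose that $R(k,\ell)^m\le2^{kL/8}$. Consider a $q$-pass algorithm on at most $m$ samples with memory $s$, where $qs\le kL/12$. Every event $E$ determined by $u$ and the states at the ends of the $q$ passes satisfies
\[
\Pp_1[E]\le2^L\,\Pp_0[E]+\eta,\qquad\text{where}\quad\eta=qm^2\big(4m\,2^{4L-\ell}+2^{-kL/4}\big).
\]
\end{theorem}

The hypothesis and the error are monotone in $m$, so we may assume there are exactly $m$ samples. Put $\Lambda=2^L$ and $\theta=2\Lambda2^{-\ell}$. We may also assume $2m\theta\le1$, since otherwise $\eta>1$.

\paragraph{Parallel Runs.}
Fix a number of passes $t\le q$, a position $0\le i\le m$, and a tuple of states $g\in\Sigma^t$. The \emph{parallel run} $(t,i,g)$ is the process $V_i,\dots,V_m\in\Sigma^t$ given by
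\[
V_i=g,\qquad V_j=\big(\tau_{1,j}(V_{j-1,1},x_j),\ \dots,\ \tau_{t,j}(V_{j-1,t},x_j)\big).
\]
It is defined for every $g$, whether or not the real execution enters position $i$ in the states $g$. Note that $V_j$ depends only on $x_{i+1},\dots,x_j$. Let $p_j(v)=\Pp_0[V_j=v]$.

We define a truncated likelihood ratio $A_j$ by recursion on $j$. Let $A_i\equiv1$. Say that the run \emph{flags $u$ at $j$} if $A_j(V_j,u)>\Lambda$. For $j>i$, define $A_j$ by
\begin{equation}\label{eq:A}
p_j(v)\,A_j(v,u)=\Pr_{x_{i+1},\dots,x_j\sim D_u}\big[V_j=v,\text{ and the run does not flag $u$ before $j$}\big].
\end{equation}
The next lemma bounds the mass that is flagged at one step.

\begin{lemma}\label{lem:mass}
For every parallel run, every $j$ and every $v$,
\[
p_j(v)\,\E_u\big[A_j(v,u)\,\one\{A_j(v,u)>\Lambda\}\big]\ \le\ 4m\Lambda^22^{-\ell}\,p_j(v)+\Lambda\,2^{-3kL/4}.
\]
\end{lemma}

We first deduce the theorem.

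\begin{proof}[Proof of Theorem~\ref{thm:general}]
Consider the real execution under $\Pp_1$. For $t\in[q]$ and $0\le i<j\le m$, say that \emph{alarm $(t,i,j)$ rings} if the parallel run
\[
\big(t,\ i,\ (\sigma_{1,i},\dots,\sigma_{t,i})\big)
\]
flags the true $u$ at $j$. Along this run, $V_j=(\sigma_{1,j},\dots,\sigma_{t,j})$. We order the alarms lexicographically by $(t,j)$, that is, by the time at which the execution reaches their right endpoint. If any alarm rings, then some alarm rings while no strictly earlier one does.

Fix $(t,i,j)$. We bound the probability that this alarm rings and no strictly earlier one does. Define the \emph{record}
\[
\pi=(\sigma_{h,0},\ \sigma_{h,i},\ \sigma_{h,j})_{h\le t},
\]
which takes at most $2^{3qs}$ values. For a fixed value of $\pi$, the execution has record $\pi$ if and only if three events hold:
\begin{enumerate}
\item the parallel run $(t,0,(\sigma_{h,0})_{h\le t})$ is in state $(\sigma_{h,i})_{h\le t}$ at position $i$;
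\item the parallel run $(t,i,(\sigma_{h,i})_{h\le t})$ is in state $(\sigma_{h,j})_{h\le t}$ at position $j$;
\item the parallel run $(t-1,j,(\sigma_{h,j})_{h\le t-1})$ is in state $(\sigma_{h+1,0})_{h\le t-1}$ at position $m$.
\end{enumerate}
The third event is vacuous when $t=1$. The three runs use disjoint sets of samples. Let $p^{(1)},p^{(2)},p^{(3)}$ be the null probabilities of the three events. Then $\sum_\pi p^{(1)}p^{(2)}p^{(3)}=1$.

Suppose that no strictly earlier alarm rings. The alarms $(t,0,j')$ with $j'\le i$ are earlier, so the first run does not flag $u$ at or before $i$. By \eqref{eq:A}, for each fixed $u$ the probability under $D_u$ of this together with event 1 is at most $\Lambda p^{(1)}$. The alarms $(t-1,j,j')$ with $j'\le m$ are also earlier, so the third run contributes at most $\Lambda p^{(3)}$ in the same way.

The second run flags $u$ at $j$ and not before. By \eqref{eq:A} it contributes $p^{(2)}A\,\one\{A>\Lambda\}$, where $A=A_j\big((\sigma_{h,j})_{h\le t},u\big)$.

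Given $u$, the three sets of samples are independent. So the probability we want is at most
\begin{align*}
\Lambda^2\sum_\pi p^{(1)}p^{(3)}\cdot p^{(2)}\E_u\big[A\,\one\{A>\Lambda\}\big]
&\le\Lambda^2\Big(4m\Lambda^22^{-\ell}+2^{3qs}\Lambda2^{-3kL/4}\Big)\\
&\le4m\,2^{4L-\ell}+2^{-kL/4}.
\end{align*}
The first step is Lemma~\ref{lem:mass}. The second uses $3qs\le kL/4$ and $3L\le kL/4$. There are at most $qm^2$ alarms, so the probability that any alarm rings is at most $\eta$.

Finally, fix values $v=(\sigma_{1,m},\dots,\sigma_{q,m})$ for the end-of-pass states. They determine the initial states $g$ of all the passes. The execution produces $v$ if and only if the parallel run $(q,0,g)$ ends in $v$. If no alarm rings, that run never flags $u$. By \eqref{eq:A}, for each $u$,
\[
\Pr_{D_u}[\text{the end-of-pass states are $v$, and no alarm rings}]\le\Lambda\,\Pp_0[\text{the end-of-pass states are $v$}].
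\]
Summing over $v$ with $(v,u)\in E$ and averaging over $u$ gives $\Pp_1[E]\le\Lambda\Pp_0[E]+\eta$.
\end{proof}

It remains to prove the lemma.

\begin{proof}[Proof of Lemma~\ref{lem:mass}]
Fix a measurable set $S$ of parameters $u$, and let $M_j(v)=\E_u[\one_S(u)A_j(v,u)]$. Write $R=R(k,\ell)$ and $K=2^{L/8}$. We first show that
\begin{equation}\label{eq:moment}
\big(\Ez\, M_j(V_j)^k\big)^{1/k}\le K\big(\mu(S)+2m\theta\big).
\end{equation}
Let $f_v(u)=\one_S(u)A_j(v,u)\one\{A_j(v,u)\le\Lambda\}$, so that $0\le f_v\le\Lambda$. By \eqref{eq:A},
\[
M_{j+1}(V_{j+1})=\Ez\Big[\,\E_u\big[f_{V_j}(u)\,\ol D_u(x_{j+1})\big]\ \Big|\ V_{j+1}\Big].
\]
We bound the $k$-th moment of the inner expectation, for fixed $V_j=v$, over $x_{j+1}\sim D_\emptyset$. There are two cases.
\begin{itemize}
\item If $\E_uf_v\ge\theta$, then the distribution proportional to $f_v\mu$ is $2^\ell$-dense. The moment is at most $R\,(\E_uf_v)^k\le R\,M_j(v)^k$.
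\item If $\E_uf_v<\theta$, replace $f_v$ by the larger function $f_v+\theta$. Its mean lies in $[\theta,2\theta]$, and $(\Lambda+\theta)/\theta\le2^\ell$. The moment is at most $R\,(2\theta)^k$.
\end{itemize}
Since $x_{j+1}$ is independent of $V_j$, Jensen's inequality gives
\[
\Ez\, M_{j+1}(V_{j+1})^k\le R\,\big(\Ez\, M_j(V_j)^k+(2\theta)^k\big).
\]
Starting from $M_i=\mu(S)$, we get $\Ez\, M_j(V_j)^k\le R^m(\mu(S)^k+m(2\theta)^k)$. This proves \eqref{eq:moment}.

Now fix $v$, and choose $S=\{u:A_j(v,u)>\Lambda\}$. Write $p=p_j(v)$ and $M=M_j(v)$. The quantity to be bounded is $pM$. Keeping only the term $V_j=v$ in \eqref{eq:moment} gives
\begin{equation}\label{eq:one-state}
p^{1/k}M\le K\big(\mu(S)+2m\theta\big).
\end{equation}
In particular $M$ is finite, and $\mu(S)\le M/\Lambda$ by Markov's inequality.

If $p^{1/k}\ge2K/\Lambda$, then $K\mu(S)\le p^{1/k}M/2$. So \eqref{eq:one-state} gives $M\le4Km\theta/p^{1/k}\le2m\theta\Lambda=4m\Lambda^22^{-\ell}$.

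If $p^{1/k}<2K/\Lambda$, we use $\mu(S)+2m\theta\le2$ in \eqref{eq:one-state} and get
\[
pM\le2Kp^{1-1/k}\le\Lambda\,(2K/\Lambda)^k\le\Lambda\,2^{-3kL/4},
\]
because $2K\le2^{L/4}$ for $L\ge8$.
\end{proof}

\section{Bounds on Statistical Dimension Imply Bounds on Moments}\label{sec:sda}

\begin{lemma}\label{lem:moments}
If $\ol D_u\le1+b$ for all $u$ and $\SDA(m_0)\ge2^\ell$, then for every $k\ge2$,
\[
R(k,\ell)\le1+\frac{k\big((1+b)^k-1\big)}{b\,m_0}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the choice of $k$, Lemma~\ref{lem:moments} gives $R(k,\ell)\le1+k\ell/(100m)$. Hence $R(k,\ell)^m\le e^{k\ell/100}\le2^{k\ell/64}$. Apply Theorem~\ref{thm:general} with $L=\ell/8$. We have $qs\le k\ell/100\le kL/12$. Since $k\ge16$, the error is $qm^2(4m2^{-\ell/2}+2^{-k\ell/32})\le5qm^32^{-\ell/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
Let $\nu$ be $2^\ell$-dense and $\psi=\ol D_\nu-1$. Then $-1\le\psi\le b$, $\E\psi=0$, and $\E\psi^2=\E_{u,v\sim\nu}\ip{\phi_u,\phi_v}\le1/m_0$. The function
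\[
\frac{(1+y)^k-1-ky}{y^2}=k(k-1)\int_0^1(1-z)(1+zy)^{k-2}\,dz
\]
is nondecreasing for $y\ge-1$. By the mean value theorem its value at $y=b$ is at most $k((1+b)^k-1)/b$. Substitute $y=\psi$ and take expectations.
\end{proof}

The same theorem covers the framework of \cite{GRT18}. There $u$ is uniform in a finite set $\mathcal U$, and a sample is $(a,\mathsf M(a,u))$ for a uniformly random row $a$ of a sign matrix $\mathsf M$. The matrix is a \emph{$(k,\ell)$-$L_2$-extractor with error $2^{-r}$} if, for every probability density $f$ on $\mathcal U$ with $\E f^2\le2^{2\ell}$, at most a $2^{-k}$ fraction of the rows satisfy $|\E_uf(u)\mathsf M(a,u)|\ge2^{-r}$.

\begin{corollary}\label{cor:extractor}
Let $\mathsf M$ be such an extractor, with $k,\ell,r\ge200$. If $qs\le k\ell/200$ and $qm\le2^{\min(k,\ell,r)/20}$, then every $q$-pass algorithm with memory $s$ finds $u$ with probability at most $2^{-\Omega(\ell)}$.
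\end{corollary}
\begin{proof}
Let the null distribution have a uniformly random label. Then $R(k/2,\ell)\le(1+2^{-r})^{k/2}+2^{k/2-k}$. So Theorem~\ref{thm:general} applies with moment order $k/2$ and $L=\ell/8$, and its error is at most $5qm^32^{-\ell/2}$. Point masses violate the extractor property, so $|\mathcal U|>2^{2\ell}$. Hence the success probability under $\Pp_0$ is at most $2^{-2\ell}$.
\end{proof}

\section{Specialization to Noise-Robust Problems}\label{sec:noise}

In this section we prove Theorem~\ref{thm:test}. We use the following level-$d$ inequality.

\begin{lemma}\label{lem:level}
Suppose that $|\phi_u|\le b$ and $\E_{u,v\sim\mu}|\ip{\phi_u,\phi_v}|\le b^22^{-r}$, and that $m^{6d}\le2^r$. Let $\mathcal T$ be a family of $d$-subsets of $[m]$. Let $\mathcal W$ be a family of at most $2^S$ functions of $u$ with values in $[-1,1]$. Then, with $t=\lceil2S/r\rceil+1$,
\[
\Ez\max_{w\in\mathcal W}\Big|\sum_{T\in\mathcal T}\E_u\big[w(u)\,\phi_u(x_T)\big]\Big|\le4\,b^d\binom{t+d}{d}^{1/2}.
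\]
\end{lemma}

We also use the bound
\begin{equation}\label{eq:binom}
\binom{t+d}{d}\le z^{-d}(1-z)^{-t}\qquad(0<z<1),
\end{equation}
which holds because a binomial probability is at most $1$.

\subsection{Reduction to the Low-Degree Likelihood Ratio}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Let $d=\lfloor r/(40\log m)\rfloor$, so that $m^d\le2^{r/40}$. Recall that $\log^2m\le cr$. By taking $c$ small we may assume that $d\ge r/(80\log m)$, and that $d/\log m$ exceeds any constant depending on $\delta$.

\emph{The decomposition.} Expand $\prod_i(1+\phi_u(x_i))$, and group the sets $T$ with $|T|\ge d$ by their $d$-th smallest element. This gives the identity of \cite{FK18}:
\[
\prod_{i=1}^m\ol D_u(x_i)=\sum_{|T|<d}\phi_u(x_T)+\sum_{j=1}^mH_j\prod_{i>j}\ol D_u(x_i),
\qquad H_j=\sum_{\substack{|T|=d\\ \max T=j}}\phi_u(x_T).
\]
Let $F(x)$ be the probability that the test accepts the data $x$. Then
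\begin{equation}\label{eq:FK}
\Pp_1[\text{accept}]-\Pp_0[\text{accept}]=\Ez\big[F\cdot(L_m^{\le d-1}-1)\big]+\sum_{j=1}^m\Ez\Big[F\,H_j\prod_{i>j}\ol D_u(x_i)\Big].
\end{equation}
By \eqref{eq:ldlr} and $|\ip{\phi_u,\phi_v}|\le1$, the first term has absolute value at most $(m^d2^{-r})^{1/2}\le2^{-r/4}$.

Fix $j$, and let $\pi=(\sigma_{h,0},\sigma_{h,j})_{h\le q}$. The event that $\pi$ takes a given value is the intersection of an event about $x_{\le j}$ and an event about $x_{>j}$. Given $\pi$, the output depends only on $x_{>j}$, while $H_j$ depends only on $x_{\le j}$ and $u$. So the $j$-th term of \eqref{eq:FK} equals
\[
\mathbb E^{(j)}\big[F\cdot G(\pi,u)\big],\qquad\text{where}\quad G(\pi,u)=\Ez[H_j\mid\pi,u].
\]
Here $\mathbb E^{(j)}$ refers to the hybrid experiment in which $x_{\le j}$ is drawn from $D_\emptyset$ and $x_{>j}$ from $D_u$. It therefore suffices to bound $\mathbb E^{(j)}|G|$.

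\emph{The bound under the null.} Let $w_\pi(u)$ be the sign of $G(\pi,u)$. Then $\Ez|G|=\Ez[w_\pi(u)H_j]$, and there are at most $2^{2qs}$ functions $w_\pi$. By Lemma~\ref{lem:level},
\[
\Ez|G|\le4b^d\binom{t+d}{d}^{1/2}\qquad\text{with}\quad t\le 4qs/r+2.
\]
Either hypothesis on the memory gives $t\le\delta^2d/(4b^2)$ when $c$ is small. Apply \eqref{eq:binom} with $z=b^2/(1-\delta)\le1-\delta$, for which $(1-z)^{-1}\le e^{z/\delta}\le e^{2b^2/\delta}$. This gives $b^{2d}\binom{t+d}{d}\le e^{-\delta d+2tb^2/\delta}\le e^{-\delta d/2}$. Hence
\begin{equation}\label{eq:nullG}
\Ez|G|\le4e^{-\delta d/4}.
\end{equation}

\emph{One pass.} If $q=1$, then $\pi$ depends only on $x_{\le j}$, so $\mathbb E^{(j)}|G|=\Ez|G|$. The advantage is at most $2^{-r/4}+4me^{-\delta d/4}$, which proves this case.

\emph{Several passes.} Fix $x_{\le j}$ and absorb it into the transition maps. What remains is a $q$-pass algorithm with memory $s$ on $x_{>j}$, and $\pi$ is a function of its end-of-pass states. We apply Theorem~\ref{thm:general} to it with
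\[
\ell=r/4,\qquad k=r/(8b),\qquad L=\delta d/8.
\]
For every $2^\ell$-dense $\nu$ we have $\E_{u,v\sim\nu}|\ip{\phi_u,\phi_v}|\le b^22^{-r/2}$. Also $(1+b)^k\le2^{r/5}$. Lemma~\ref{lem:moments} gives $R(k,\ell)\le1+k2^{-3r/10}$, so $R(k,\ell)^m\le2^{kL/8}$. The condition $qs\le kL/12$ holds when $c$ is small. Since $4L\le r/160$ and $kL\ge r$, the error satisfies $\eta\le5qm^32^{-r/4+r/160}$.

We have $|G|\le m^d$. Apply the theorem to the events $\{|G|>y\}$, integrate over $y\in[0,m^d]$, and average over $x_{\le j}$. This yields
\[
\mathbb E^{(j)}|G|\le2^L\,\Ez|G|+m^d\eta.
\]
(For $j=m$ this is immediate.) By \eqref{eq:nullG}, and because $m^{d+1}\eta\le2^{-r/8}$, the advantage is at most
\[
2^{-r/4}+4me^{-\delta d/8}+2^{-r/8}\le2^{-cr/\log m}.\qedhere
\]
\end{proof}

\subsection{The Level-$d$ Inequality}

Call a sequence of sets $T_1,\dots,T_t$ \emph{triangular} if each $T_p$ has an element outside $T_1\cup\dots\cup T_{p-1}$. The next claim is proved by the recursion familiar from the Sauer--Shelah lemma.

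\begin{claim}\label{claim:tri}
A family of $d$-sets with no triangular sequence of length $t+1$ has at most $\binom{t+d}{d}$ members.
\end{claim}
\begin{proof}
The claim is clear if $d=0$, if $t=0$, or if the family is empty. Otherwise choose an element $e$ of some member. The members that avoid $e$ contain no triangular sequence of length $t$, since we could append a member containing $e$. The members that contain $e$ give, after $e$ is deleted, a family of $(d-1)$-sets with no triangular sequence of length $t+1$. By induction the total is at most $\binom{t-1+d}{d}+\binom{t+d-1}{d-1}=\binom{t+d}{d}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:level}]
Dividing $\phi_u$ by $b$, we may assume $b=1$. For every function $w$ with $|w|\le1$,
\begin{equation}\label{eq:fresh}
\E_{x\sim D_\emptyset}\big(\E_u[w(u)\phi_u(x)]\big)^2=\E_{u,v\sim\mu}\big[w(u)w(v)\ip{\phi_u,\phi_v}\big]\le2^{-r}.
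\end{equation}
Let $c_T(w)=\E_u[w(u)\phi_u(x_T)]$. Call $T$ \emph{heavy for $w$} if $|c_T(w)|\ge m^{-d}$. For each $w$, the sets that are not heavy contribute at most $1$ in total.

\emph{There are few heavy sets.} Fix $w$ and a triangular sequence $T_1,\dots,T_t$. Let $j$ be an element of $T_p$ that lies in no earlier set, and condition on all samples except $x_j$. This determines whether $T_1,\dots,T_{p-1}$ are heavy. By \eqref{eq:fresh} and Chebyshev's inequality, $T_p$ is heavy with conditional probability at most $m^{2d}2^{-r}$. A union bound shows that some $w\in\mathcal W$ has a triangular sequence of $t$ heavy sets with probability at most
\[
2^S\,m^{dt}\,(m^{2d}2^{-r})^t\le2^{S-rt/2}\le2^{-r/2}\le m^{-d}.
\]
The sum in the lemma is always at most $m^d$, so this event contributes at most $1$ to the expectation. Outside it, Claim~\ref{claim:tri} shows that every $w$ has at most $N=\binom{t+d}{d}$ heavy sets.

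\emph{The coefficients have small $\ell_2$ norm.} Let $\Gamma$ be the Gram matrix with entries $\Gamma_{T,T'}=\E_u[\phi_u(x_T)\phi_u(x_{T'})]$ for $T,T'\in\mathcal T$. For every $w\in\mathcal W$ we have $\sum_Tc_T(w)^2\le\|\Gamma\|_{\rm op}$. The diagonal entries of $\Gamma$ are at most $1$. For $T\ne T'$, apply \eqref{eq:fresh} to a sample that lies in exactly one of the two sets. This gives $\Ez|\Gamma_{T,T'}|\le2^{-r/2}$. Hence $\Ez\|\Gamma\|_{\rm op}\le1+m^{2d}2^{-r/2}\le2$.

By Cauchy--Schwarz, at most $N$ heavy sets contribute at most $(N\|\Gamma\|_{\rm op})^{1/2}$. The total expectation is at most $2+\sqrt{2N}\le4\sqrt N$.
\end{proof}

\section{Example Applications}\label{sec:examples}

Throughout this section $n$ is sufficiently large.

\subsection{Parity}

\begin{problem}[Parity with bias $\beta\in(0,1\rbrack$]
A sample is a pair $(a,y)\in\F_2^n\times\{\pm1\}$.
\begin{itemize}
\item Null: $(a,y)$ is uniform.
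\item Alternate: $u$ is uniform in $\F_2^n$, $a$ is uniform, and $y=(-1)^{\ip{a,u}}$ with probability $(1+\beta)/2$.
\end{itemize}
\end{problem}

Here $\phi_u(a,y)=\beta y(-1)^{\ip{a,u}}$, so $\ip{\phi_u,\phi_v}=\beta^2\one\{u=v\}$.

\begin{theorem}\label{thm:parity}
If $qs\le n^2/(800\beta)$ and $qm\le2^{n/20}$, then every $q$-pass algorithm with memory $s$ finds $u$ with probability at most $6\cdot2^{-n/10}$. Conversely, for $\beta=1$ and every $q\le n$, some $q$-pass algorithm with memory $O(n^2/q)$ finds $u$ from $n$ samples with probability at least $1/4$.
\end{theorem}
\begin{proof}
Under a $2^{n/2}$-dense distribution, $u=v$ has probability at most $2^{-n/2}$. So Theorem~\ref{thm:main} applies with $b=\beta$, $\ell=n/2$ and $m_0=2^{n/2}/\beta^2$. These values give $k\ge n/(4\beta)$. Under $\Pp_0$ the output equals $u$ with probability $2^{-n}$. The success probability is therefore at most $2^{n/16-n}+5\cdot2^{3n/20-n/4}\le6\cdot2^{-n/10}$. The algorithm is in Appendix~\ref{app:upper}.
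\end{proof}

\paragraph{Comparison with prior work.}
For $\beta=1$, the lower bound was known for $q=1$ \cite{Raz16} and for constant $q$ \cite{LTWY23}. The latter paper also gives an upper bound of $O(n^2/\log q)$. Theorem~\ref{thm:parity} closes the gap for all $q\le n$. For example, $\sqrt n$ passes need $\Theta(n^{3/2})$ bits.

\subsection{Noisy Parity and Quantum Memory}

Theorem~\ref{thm:test} applies to noisy parity with $b=\beta$ and $r=n$.

\begin{corollary}\label{cor:lpn}
For every $\delta\in(0,1/2]$ there is $c>0$ such that the following holds for $\beta\le1-\delta$, $2\le m\le2^{\sqrt{cn}}$ and $q\le2^{n/40}$. A test with advantage above $2^{-cn/\log m}$ needs $qs>cn^2/(\beta\log m)$. If it makes one pass, it needs $s>cn^2/(\beta^2\log m)$.
\end{corollary}

A \emph{one-pass test with $s$ qubits} keeps a quantum state of dimension $2^s$. At step $j$ it applies an arbitrary channel that depends on $j$ and on the classical sample $x_j$. At the end it makes a two-outcome measurement. Classical memory is counted among the $s$ qubits.

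\begin{theorem}\label{thm:quantum}
For every $\delta\in(0,1/2]$ there is $c>0$ such that the following holds for $\beta\le1-\delta$ and $2\le m\le2^{\sqrt{cn}}$. Every one-pass test with $s\le cn^2/(\beta\log m)$ qubits has advantage at most $2^{-cn/\log m}$.
\end{theorem}
\begin{proof}
Let $d=\lfloor n/(40\log m)\rfloor$. The identity \eqref{eq:FK} holds for any test, and its first term is at most $2^{-n/4}$ as before. Fix $j$, and let $\rho(x_{\le j})$ be the state after $j$ samples. Suppose the remaining samples come from $D_u$. The probability of acceptance is then $\tr(\rho W_u)$, for an operator $0\preceq W_u\preceq I$ that does not depend on $x_{\le j}$.

Write $a_T=\sum_{i\in T}a_i$, $y_T=\prod_{i\in T}y_i$ and $\widehat W(\alpha)=\E_u[(-1)^{\ip{\alpha,u}}W_u]$. The $j$-th term of \eqref{eq:FK} is $\beta^d\,\Ez\tr(\rho Z)$, where
\[
Z=\sum_{|T|=d,\ \max T=j}y_T\,\widehat W(a_T).
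\]
Its absolute value is at most $\beta^d\,\Ez\|Z\|_{\rm op}$. We bound $\Ez\|Z\|_{\rm op}$ by the trace of an even power $Z^P$.

Each $\widehat W(\alpha)$ is a Hermitian contraction. By Parseval's identity, $\E_\alpha\|\widehat W(\alpha)\xi\|^2\le2^{-n}\|\xi\|^2$ for every vector $\xi$ and uniformly random $\alpha$. View sets as vectors in $\F_2^m$, and consider a sequence $T_1,\dots,T_P$ of rank $t$. Apply $\widehat W(a_{T_1}),\widehat W(a_{T_2}),\dots$ in turn to a unit vector. Whenever $T_p$ is outside the span of its predecessors, $a_{T_p}$ is uniform and independent of $a_{T_1},\dots,a_{T_{p-1}}$. At each such step the mean squared norm shrinks by a factor of $2^{-n}$. Hence
\[
\Ez\big|\tr\big(\widehat W(a_{T_P})\cdots\widehat W(a_{T_1})\big)\big|\le2^s\,2^{-nt/2}.
\]

Next we count the sequences of rank $t$. There are at most $m^{dt}\le2^{nt/4}$ choices for their span. A vector in a $t$-dimensional subspace is determined by a suitable set of $t$ of its coordinates. So the span contains at most $\sum_{i\le d}\binom ti\le\binom{t+d}{d}$ vectors of weight $d$. Therefore
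\[
\Ez\tr Z^P\le2^s\sum_{t\ge1}2^{-nt/4}\binom{t+d}{d}^P.
\]
Take $P=2\lfloor\delta n/(100\beta)\rfloor$, and apply \eqref{eq:binom} with $z=\beta/(1-\delta/2)\le1-\delta/2$. Then $(1-z)^{-P}\le e^{4\beta P/\delta}\le2^{n/8}$, so $\Ez\tr Z^P\le2^sz^{-dP}$. It follows that
\[
\beta^d\,\Ez\|Z\|_{\rm op}\le2^{s/P}(1-\delta/2)^d\le e^{-\delta d/4},
\]
since $s/P\le\delta d/4$ when $c$ is small. The advantage is at most $2^{-n/4}+me^{-\delta d/4}\le2^{-cn/\log m}$.
\end{proof}

\paragraph{Comparison with prior work.}
Storing $O(n/\beta^2)$ samples solves the problem with $O(n^2/\beta^2)$ bits. Garg, Kothari, Liu and Raz \cite{GKLR21} proved a one-pass lower bound of $\Omega(n^2/\beta)$ for learning, and conjectured $\Omega(n^2/\beta^2)$. A one-pass learner gives a one-pass test, by checking its output on $O(1/\beta^2)$ more samples. So Corollary~\ref{cor:lpn} proves their conjecture up to a factor of $\log m$, for $m\le2^{c\sqrt n}$. The case of exponentially many samples remains open.

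Liu, Raz and Zhan \cite{LRZ23} showed that parity learning needs $\Omega(n^2)$ classical bits, or $\Omega(n)$ qubits, or exponentially many samples. They asked whether $\Omega(n^2)$ qubits are needed. With constant noise and polynomially many samples, Theorem~\ref{thm:quantum} gives $\Omega(n^2/\log n)$ qubits. We are not aware of an earlier superlinear bound. Our proof does not cover the noiseless case.

\subsection{Non-Gaussian Component Analysis}

\begin{problem}
Let $B$ be a distribution on $\mathbb R$ that matches the first $p$ moments of $\mathcal N(0,1)$, and whose density relative to $\mathcal N(0,1)$ is at most $2$.
\begin{itemize}
\item Null: $D_\emptyset=\mathcal N(0,I_n)$.
\item Alternate: $u$ is a uniformly random unit vector. Under $D_u$, the component along $u$ has law $B$, and the orthogonal component is an independent standard Gaussian.
\end{itemize}
\end{problem}

\begin{corollary}\label{cor:ngca}
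Let $32\le p\le n/10$. If $qs\le np/8000$ and $qm\le2^{p/30}$, then every $q$-pass algorithm with memory $s$ outputs a unit vector $\hat u$ with $|\ip{\hat u,u}|\ge1/2$ with probability at most $2^{-\Omega(n)}$.
\end{corollary}
\begin{proof}
By \cite[Lemma 3.4]{DKS17}, $|\ip{\phi_u,\phi_v}|\le|\ip{u,v}|^{p+1}\chi^2(B,\mathcal N(0,1))$, and the $\chi^2$ factor is at most $2$. A uniformly random unit vector has inner product at least $1/2$ in absolute value with a fixed unit vector with probability at most $2e^{-n/8}$. For $\ell=n/40$ and every $2^\ell$-dense $\nu$, this gives
\[
\E_{u,v\sim\nu}|\ip{\phi_u,\phi_v}|\le2^{-p}+4\cdot2^{2\ell}e^{-n/8}\le2^{1-p}.
\]
So Theorem~\ref{thm:main} applies with $b=1$, $m_0=2^{p-1}$ and $k\ge p/2$. The success probability is at most $2^{n/320}\cdot2e^{-n/8}+5\cdot2^{p/10-n/80}$.
\end{proof}

\paragraph{Comparison with prior work.}
The correlation bound is the one behind the SQ lower bounds of \cite{DKS17}. The memory bound exceeds the $O(n)$ bits needed to write down the answer by a factor of order $p/q$.

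\appendix
\section{A Matching Algorithm for Parity}\label{app:upper}

We prove the second part of Theorem~\ref{thm:parity}. The algorithm is Coppersmith's block Wiedemann method \cite{Cop94}, whose analysis is short for a uniformly random matrix. Write the $n$ samples as a linear system $Xu=y$ over $\F_2$. The matrix $X$ is uniform, so it is invertible with probability more than $0.288$. If $q\le300$, we store the system and solve it.

Otherwise let $w=\lceil300n/q\rceil$, so that $300\le w\le n$, and let $t=\lceil2n/w\rceil$. Draw uniform matrices $U,V\in\F_2^{n\times w}$, and put
\[
K=[V,\ XV,\ \dots,\ X^{t-1}V],\qquad K'=[U,\ X^\top U,\ \dots,\ (X^\top)^{t-1}U].
\]
One pass multiplies a stored $n\times(w+1)$ matrix by $X$. In $2t-1$ passes we can therefore compute $U^\top X^iV$ for $i\le2t-1$ and $U^\top X^iy$ for $i\le t-1$. These take $O(tw^2)=O(nw)$ bits, and they determine $K'^\top XK$ and $K'^\top y$.

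Choose any solution $z$ of $K'^\top XKz=K'^\top y$. If $X$ is invertible and $K,K'$ both have rank $n$, then a solution exists and $Kz=u$. Horner's rule computes $Kz$ in $t-1$ more passes. In total we use at most $3t\le q$ passes and $O(nw)=O(n^2/q)$ bits.

It remains to bound the probability that $K$ has rank less than $n$. Reveal its columns block by block. Keep a column if it is linearly independent of those kept earlier, and in the next block reveal only the images under $X$ of the columns just kept. The kept columns are linearly independent, so each revealed column is uniform given the past. The expected number of columns discarded before the rank reaches $n$ is at most $\sum_{i\ge1}1/(2^i-1)<2$. So with probability at least $1-4/w$, fewer than $w/2$ are discarded. In that case each block raises the rank by at least $w/2$ until it reaches $n$, and $t$ blocks suffice.

The same argument applies to $K'$. The algorithm succeeds with probability at least $0.288-8/w\ge1/4$. \qed

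\end{document}
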